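\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\nc}{\newcommand}
\nc{\RR}{\mathbb R}
\nc{\G}{\mathsf G}\nc{\Q}{\mathsf Q}\nc{\N}{\mathsf N}\nc{\So}{\mathsf S}\nc{\Z}{\mathsf Z}
\nc{\Gl}{\mathsf{GL}}\nc{\Sl}{\mathsf{SL}}\nc{\SO}{\mathsf{SO}}
\nc{\ggo}{\mathfrak g}\nc{\qg}{\mathfrak q}\nc{\ngo}{\mathfrak n}\nc{\ag}{\mathfrak a}
\nc{\ig}{\mathfrak i}\nc{\lgo}{\mathfrak l}\nc{\rg}{\mathfrak r}\nc{\pg}{\mathfrak p}
\nc{\mg}{\mathfrak m}\nc{\hca}{\mathcal H}\nc{\gca}{\mathcal G}
\nc{\la}{\langle}\nc{\ra}{\rangle}
\nc{\ric}{\operatorname{ric}}\nc{\Ric}{\operatorname{Ric}}\nc{\tr}{\operatorname{tr}}
\nc{\ad}{\operatorname{ad}}\nc{\Ad}{\operatorname{Ad}}\nc{\Aut}{\operatorname{Aut}}
\nc{\Iso}{\operatorname{Iso}}\nc{\End}{\operatorname{End}}\nc{\Id}{\operatorname{Id}}
\nc{\divg}{\operatorname{div}}\nc{\vol}{\operatorname{vol}}\nc{\rad}{\operatorname{rad}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
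\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Splitting of negative Einstein manifolds with symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the splitting conjecture of B\"ohm and Lafuente: a negative Einstein manifold on which a connected Lie group acts isometrically and cocompactly is the product of an Einstein solvmanifold and a compact manifold. The proof is based on the moment map estimate of real geometric invariant theory. It also yields a structure theorem for disconnected groups and, with no bound on the sectional curvature, a splitting theorem for the universal covers of negative Einstein manifolds of finite volume.
\end{abstract}

\maketitle

\tableofcontents

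\section{Introduction}

By a classical theorem of Bochner, a compact manifold of negative Ricci curvature has no continuous symmetries. Non-compact manifolds behave differently, even when they are Einstein: the symmetric spaces of non-compact type, and more generally the Einstein solvmanifolds \cite{Heb,Lau}, are homogeneous. The product of such a space with a compact Einstein manifold having the same Einstein constant is again Einstein, and a connected Lie group acts on it with compact orbit space.

In \cite{BL23}, B\"ohm and Lafuente studied negative Einstein manifolds with an isometric action of a connected Lie group whose orbit space is compact and smooth. They showed that the nilradical acts polarly, with nilsoliton orbits, and they deduced the Alekseevskii conjecture. They conjectured that the above products are the only examples with cocompact connected symmetry, and confirmed this in \cite{BLu} for unimodular groups, in which case the solvmanifold is symmetric. To the best of our knowledge the non-unimodular case, which accounts for all non-symmetric Einstein solvmanifolds, has remained open.

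In this article we prove the conjecture, and we determine what becomes of it when the group is disconnected or the quotient merely has finite volume.

We use the following terminology. A \emph{negative Einstein manifold} is a connected, complete Riemannian manifold $(M,g)$ with $\ric=-g$. It is an \emph{Einstein solvmanifold} if it is a simply connected solvable Lie group with a left-invariant metric. A point is allowed in both cases. An action is \emph{cocompact} if some compact set meets every orbit, and $\G_0$ denotes the identity component of a Lie group $\G$.

\begin{theorem}\label{thm_split}
Let $(M,g)$ be a negative Einstein manifold on which a connected Lie group acts isometrically and cocompactly. Then $(M,g)$ is the Riemannian product of an Einstein solvmanifold $\So$ and a compact negative Einstein manifold. If the action is proper, its orbits are the slices $\So\times\{b\}$.
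\end{theorem}

Connectedness cannot be dropped, see Section \ref{sec_examples}. In general the metric on the solvmanifold varies, and it does so harmonically.

\begin{theorem}\label{thm_structure}
Let $(M,g)$ be a simply connected negative Einstein manifold whose full isometry group acts cocompactly. Then $(M,g)$ is isometric to $(\So\times B,\,g_b+g_B)$, where $(g_b)_{b\in B}$ is a family of left-invariant metrics on a simply connected solvable Lie group $\So$, and:
\begin{itemize}
\item[(i)] The slices $\So\times\{b\}$ are the orbits of $\Iso(M,g)_0$. They are minimal, pairwise isometric, and satisfy $\ric(g_b)=-g_b$.
\item[(ii)] The endomorphism-valued one-form $L=\frac12 g_b^{-1}dg_b$ on $B$ satisfies
\[
\divg L=0,\qquad \ric_B(Y,Y')=-g_B(Y,Y')+\tr (L_YL_{Y'}).
\]
\end{itemize}
\end{theorem}

The equations in (ii) are the harmonic-Einstein equations, which arose in Lott's work on collapsing Ricci flows \cite{Lott}. For expanding solitons with nilpotent symmetry, Lafuente and Thompson obtained a reduction to these equations under additional assumptions \cite{LT}.

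Our third result replaces compactness by finiteness of the volume. Nothing is assumed about the sectional curvature, the topology or the ends.

\begin{theorem}\label{thm_finite}
The universal cover of a negative Einstein manifold of finite volume is the Riemannian product of a symmetric space of non-compact type, possibly a point, and a manifold with discrete isometry group.
\end{theorem}

For compact manifolds this is closely related to the main result of \cite{BLu}, and for compact K\"ahler manifolds it is due to Nadel \cite{Nad} and Frankel \cite{Fra}. The point here is the non-compact case; see Section \ref{sec_comparison}.

The three theorems are proved together. We pass to a cocompact subgroup $\Q$ of the symmetry group, modelled on a minimal parabolic subgroup, and consider its nilradical $\N$. The stratification theorem of real geometric invariant theory, in the form given in \cite{GIT}, attaches to $\N$ a positive endomorphism $E$ of the tangent spaces of its orbits. The moment map estimate on the stratum says that the logarithm of the $E$-weighted volume density of the orbits has Laplacian at least $\tr E$. We compare this function with $f=-\log w$, where $w$ is a positive harmonic function transforming under $\Q$ by the modular character. An averaged Bochner formula then forces $\nabla^2f=E$.

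This first step follows the strategy of \cite{BL23}. The weighted volume, the estimate for its Laplacian, its combination with Bochner's formula and the passage to a cocompact subgroup all come from there, and $w$ takes the place of the modified Helmholtz decomposition used there. Our average is a harmonic measure in the sense of Garnett \cite{Gar}; see \cite{LW} for another use of such measures in rigidity problems.

There are two new ingredients. The first is the fact that every Killing field of $\Q$ becomes \emph{parallel} on $\N\backslash M$, which is what produces the splitting. The second is an integration by parts which needs no curvature bound. It works because the derivative of the orbit metrics along the gradient of an invariant cut-off function is a block of the Hessian of that function, and this Hessian is controlled in $L^2$ by the Ricci curvature alone.

Sections \ref{sec_examples} and \ref{sec_comparison} contain examples and a comparison with other settings. In Section \ref{sec_weights} we extract what we need from geometric invariant theory, and in Section \ref{sec_average} we set up the integration. The action of the nilradical is analysed in Section \ref{sec_nil} and that of the whole group in Section \ref{sec_general}. The theorems are proved in Section \ref{sec_splitting}, and some consequences are drawn in Section \ref{sec_applications}. The constructions of $w$ and $\Q$ are deferred to two appendices.

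\section{Examples}\label{sec_examples}

We begin with the model for the equation $\nabla^2f=E$. Let $h$ be a left-invariant metric on a simply connected nilpotent Lie group $\N$ such that $E:=\Ric_h+\Id$ is a positive definite derivation. Then
\[
\big(\N\times\RR,\ h(e^{tE}\cdot,e^{tE}\cdot)+(\tr E)\,dt^2\big)
\]
is an Einstein solvmanifold. For abelian $\N$ it is a real hyperbolic space. The function $f=t\tr E$ has Hessian $E$, extended by zero on $\partial_t$, and $e^{-f}$ is harmonic.

Now let $M=\Sl_3(\RR)/\SO(3)$. The subgroup $(\Sl_2(\RR)\times\RR_{>0})\ltimes\RR^2$ of $\Sl_3(\RR)$ is transitive on $M$. If $\Sl_2(\RR)$ is replaced by a cocompact lattice, one obtains a disconnected group acting cocompactly. The orbits of its identity component are three-dimensional, and since $M$ is irreducible it does not split along them. Einstein manifolds of a similar shape which are not locally homogeneous are constructed from Higgs bundles in \cite{LT}.

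Lastly, the Einstein condition cannot be relaxed to $\ric<0$. For $n\geq3$ the group $\Sl_n(\RR)$ carries left-invariant metrics of negative Ricci curvature \cite{DL}. These are homogeneous and have compact quotients, but their universal cover is not contractible, and by Bochner's theorem it has no compact factor.

\section{Comparison with the non-positively curved and K\"ahler cases}\label{sec_comparison}

For manifolds of finite volume and non-positive sectional curvature without local Euclidean factor, the conclusion of Theorem \ref{thm_finite} is a theorem of Eberlein \cite{Ebe}. Farb and Weinberger \cite{FW} described the local symmetries of arbitrary metrics on closed aspherical manifolds. In that generality one obtains a fibration rather than a product.

If $X$ is a compact complex manifold with ample canonical bundle, Nadel \cite{Nad} proved that the identity component of the automorphism group of its universal cover is semisimple, and Frankel \cite{Fra} proved that the corresponding bounded symmetric domain splits off. Since $X$ carries a K\"ahler--Einstein metric, this splitting of the universal cover is a special case of Theorem \ref{thm_finite}. Thus it requires neither the complex structure nor compactness. The resulting statement in complex geometry is Corollary \ref{cor_kahler}.

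\section{The weights of a nilpotent Lie algebra}\label{sec_weights}

Let $\ngo$ be a nilpotent Lie algebra with bracket $\mu\in V=\Lambda^2\ngo^*\otimes\ngo$. We write $A\cdot\tau$ for the natural Lie algebra action of $A\in\End(\ngo)$ on a tensor $\tau$. Thus $\Id\cdot\mu=-\mu$, and $A\cdot\mu=0$ means that $A$ is a derivation. Let $h$ be a scalar product on $\ngo$, let $c_{ab}^d$ be the structure constants in an orthonormal basis $(U_a)$, and put $\|\mu\|^2=\sum_{a,b,d}(c_{ab}^d)^2$. The Ricci endomorphism of the corresponding left-invariant metric is given by
\begin{equation}\label{eqn_ric}
h(\Ric_hU_a,U_a)=\tfrac14\sum_{b,d}(c_{bd}^a)^2-\tfrac12\sum_{b,d}(c_{ab}^d)^2,
\end{equation}
see \cite[7.38]{Bes}. Equivalently,
\begin{equation}\label{eqn_mm}
\tr(\Ric_hA)=\tfrac14\la A\cdot\mu,\mu\ra\qquad\text{for all }A\in\End(\ngo).
\end{equation}
So $4\Ric_h/\|\mu\|^2$, which has trace $-1$, is the moment map for the action of $\Gl(\ngo)$ on $V$.

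Fix a background scalar product. By \cite[Theorem 1.3, Section 7 and Corollary 9.2]{GIT}, for $\mu\neq0$ there is a symmetric $\beta\in\End(\ngo)$, the label of the stratum of $\mu$, with these properties:
\begin{itemize}
\item[(a)] The closure of $\Gl(\ngo)\cdot\mu$ contains some $\nu\neq0$ whose moment map is $\beta$, and $\beta\cdot\nu=\|\beta\|^2\nu$.
\item[(b)] $\mu$ is a sum of eigenvectors of $\beta$ in $V$ with eigenvalues at least $\|\beta\|^2$.
\item[(c)] Every automorphism of $\mu$ has the form $k\exp(A)\,n$. Here $k$ is orthogonal, $A$ is symmetric, both commute with $\beta$, $\tr (A\beta)=0$, and $n-\Id$ maps each eigenspace of $\beta$ into the sum of those with larger eigenvalues.
\end{itemize}
The following reformulation is known \cite{Lau,BL23}. We include the short proof.

\begin{proposition}\label{prop_weights}
There are $\Aut(\ngo)$-invariant ideals $\ngo=\ngo_1\supset\dots\supset\ngo_r$ and numbers $c_1,\dots,c_r>0$ with the following properties. For a scalar product $h$, let $p_j$ be the $h$-orthogonal projection onto $\ngo_j$ and $E_h=\sum c_jp_j$. Then
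\begin{itemize}
\item[(i)] $\tr E_h^2=\tr E_h=:\kappa$, a number independent of $h$;
\item[(ii)] $\tr(\Ric_hE_h)\geq0$, with equality if and only if $E_h$ is a derivation;
\item[(iii)] $\prod_j|\det\varphi|_{\ngo_j}|^{c_j}=|\det\varphi|$ for all $\varphi\in\Aut(\ngo)$.
\end{itemize}
\end{proposition}

\begin{proof}
If $\ngo$ is abelian take $r=c_1=1$. Otherwise set $E=\Id+\beta/\|\beta\|^2$. Since $\tr\beta=-1$, we have $\tr E^2=\tr E$.

We claim that $E>0$. By (a), $E$ is a derivation of the nilpotent bracket $\nu$, whose Ricci endomorphism is $c(E-\Id)$ with $c>0$. Suppose that $EU=\lambda U$ with $U\neq0$ and $\lambda\leq0$, and put $A=\ad_\nu U$. Then $[E,A]=\lambda A$, and \eqref{eqn_mm} gives
\[
\tfrac14\|A^t\cdot\nu\|^2=\tfrac14\la[A,A^t]\cdot\nu,\nu\ra=c\tr([E,A]A^t)=c\lambda\|A\|^2\leq0 .
\]
So $A^t$ is a derivation. It preserves the lower central series, which $A$ shifts, hence $\tr A^tA=0$. Thus $U$ is central, and \eqref{eqn_ric} yields $\lambda\geq1$, a contradiction.

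Let $0<e_1<\dots<e_r$ be the eigenvalues of $E$ and $e_0=0$. Let $\ngo_j$ be the sum of the eigenspaces with eigenvalue at least $e_j$, and $c_j=e_j-e_{j-1}$. Every $E_h$ is conjugate to $E$, which proves (i). By (c) the $\ngo_j$ are $\Aut(\ngo)$-invariant, and in particular they are ideals. Also by (c), the logarithms of the two sides of (iii) are $\tr (EA)$ and $\tr A$, which are equal.

Finally, (b) says that $[\ngo_i,\ngo_j]$ lies in the sum of those $\ngo_l$ for which $e_l\geq e_i+e_j$. Take an $h$-orthonormal basis of eigenvectors of $E_h$, with eigenvalues $\lambda_a$. Then $c_{ab}^d\ne0$ implies $\lambda_d\geq\lambda_a+\lambda_b$, and (ii) follows from $\tr(\Ric_hE_h)=\frac14\sum(\lambda_d-\lambda_a-\lambda_b)(c_{ab}^d)^2$.
\end{proof}

\section{Averaging invariant functions}\label{sec_average}

Unless stated otherwise, from now on $(M,g)$ is a simply connected negative Einstein manifold, and $\G\subset\Iso(M,g)$ is a closed subgroup satisfying one of the following conditions:
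\begin{itemize}
\item[(C)] $\G$ acts cocompactly.
\item[(F)] $\G$ contains a discrete subgroup $\Gamma$ acting freely, with $\vol(\Gamma\backslash M)<\infty$.
\end{itemize}
Let $\Q\subset\G$ be a closed subgroup with $\Q\backslash\G$ compact, and put $\delta(q)=|\det\Ad(q)|_\qg|$ for $q\in\Q$. The word \emph{invariant} refers to $\Q$. The next result is proved in Appendix \ref{app_harmonic}.

\begin{proposition}\label{prop_measure}
There exist a smooth function $f$, a probability measure $m$ on $M$, and smooth invariant functions $0\leq\eta_1\leq\eta_2\leq\cdots$ converging pointwise to $1$, such that:
\begin{itemize}
\item[(i)] $f(qx)=f(x)-\log\delta(q)$ for $q\in\Q$, $\Delta f=|\nabla f|^2$, and $|\nabla f|$ is bounded.
\item[(ii)] The support of $\eta_k$ is compact modulo $\Q$, and $|\nabla\eta_k|+|\Delta\eta_k|\leq C/k$.
\item[(iii)] A continuous invariant function $\psi\geq0$ with $\int\psi\,dm=0$ vanishes.
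\item[(iv)] $\int(\divg W-\la\nabla f,W\ra)\,dm=0$ for every smooth invariant vector field $W$ whose support is compact modulo $\Q$.
\end{itemize}
\end{proposition}

In case (C) one takes $\eta_k=1$, and the limiting arguments below are not needed. Put $\Delta_f=\Delta-\la\nabla f,\nabla\,\cdot\,\ra$, and let $\psi$ be smooth and invariant. Applying (iv) to $\eta_k\psi\nabla f$, $\eta_k\nabla\psi$ and $\psi\nabla\eta_k$ we get
\begin{gather}
\int\eta_k\la\nabla\psi,\nabla f\ra\,dm=-\int\psi\la\nabla\eta_k,\nabla f\ra\,dm,\label{eqn_parts1}\\
\int\eta_k\,\Delta_f\psi\,dm=-\int\la\nabla\eta_k,\nabla\psi\ra\,dm=\int\psi\,\Delta_f\eta_k\,dm.\label{eqn_parts2}
\end{gather}
If $\psi$ is bounded, all these integrals tend to zero as $k\to\infty$. If $\psi$ has compact support modulo $\Q$, then (iv) for $\nabla\psi+\psi\nabla f$ gives $\int\Delta\psi\,dm=0$.

\begin{lemma}\label{lem_bochner}
We have $\int|\nabla^2f|^2dm=\int|\nabla f|^2dm$ and $\int|\nabla^2\eta_k|^2dm\to0$.
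\end{lemma}

\begin{proof}
For the bounded invariant function $\psi=|\nabla f|^2=\Delta f$, Bochner's formula reads
\[
\tfrac12\Delta\psi-\la\nabla f,\nabla\psi\ra=|\nabla^2f|^2-|\nabla f|^2.
\]
Multiply by $\eta_k$, integrate, and use monotone convergence. For the second claim, integrating Bochner's formula for $\eta_k$ and using \eqref{eqn_parts2} gives
\[
\int|\nabla^2\eta_k|^2dm=\int\big(|\nabla\eta_k|^2+\Delta\eta_k\,\Delta_f\eta_k\big)dm=O(k^{-2}).\qedhere
\]
\end{proof}

\begin{definition}
A smooth function $\psi$ on an open subset of $M$ is \emph{tame} if there is a constant $C$ such that
\[
|\la\nabla\psi,\nabla\phi\ra|\leq C\,(|\nabla\phi|+|\nabla^2\phi|)\qquad\text{for all }\phi\in\{f,\eta_1,\eta_2,\dots\}.
\]
\end{definition}

Functions with bounded gradient, such as $f$, are tame.

\begin{lemma}\label{lem_tame}
Let $\psi:M\to\RR$ be invariant and tame. Then $\int\la\nabla\psi,\nabla f\ra\,dm=0$. If $\Delta\psi$ is bounded from above or from below, then it is integrable and its integral is zero. The same holds for $\Delta_f\psi$.
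\end{lemma}

\begin{proof}
By Lemma \ref{lem_bochner}, $\la\nabla\psi,\nabla f\ra$ is integrable. Apply \eqref{eqn_parts1} to the bounded function $\lambda\arctan(\psi/\lambda)$, and let first $k$ and then $\lambda$ tend to infinity. Dominated convergence gives the first claim. By Lemma \ref{lem_bochner} the middle term of \eqref{eqn_parts2} tends to zero. Hence $\int\eta_k\Delta_f\psi\,dm$ and $\int\eta_k\Delta\psi\,dm$ tend to zero, and the other claims follow by monotone convergence.
\end{proof}

\begin{corollary}[Maximum principle]\label{cor_max}
Let $y\geq0$ be smooth and invariant, with $\log y$ tame on $\{y>0\}$, and let $a\geq0$. If $\Delta\log y\geq0$ on $\{y>a\}$, then $y\leq a$ or $y$ is constant. The same holds with $\Delta_f$ in place of $\Delta$.
\end{corollary}

\begin{proof}
Given $a'>a$, choose a smooth function $\zeta$ on $\RR$ with bounded derivative, such that $\zeta=0$ on $(-\infty,\log a']$ and $\zeta''>0$ elsewhere. Then $\psi=\zeta(\log y)$, extended by zero, is smooth, invariant and tame, and $\Delta\psi\geq\zeta''(\log y)|\nabla\log y|^2\geq0$. By Lemma \ref{lem_tame} and Proposition \ref{prop_measure} (iii), $\nabla y=0$ on $\{y>a'\}$. Since $M$ is connected and $a'$ is arbitrary, the claim follows. The proof for $\Delta_f$ is identical.
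\end{proof}

\section{The nilpotent case}\label{sec_nil}

Let $\ngo$ be the nilradical of $\qg$ and $\N$ the corresponding connected subgroup. It is closed and normal in $\Q$. By Lemma \ref{lem_reductive},
\begin{equation}\label{eqn_delta}
\delta(q)=|\det\Ad(q)|_\ngo|.
\end{equation}
In particular $f$ is $\N$-invariant. We identify elements of $\ggo$ with Killing fields. This reverses the sign of the bracket, which does not affect \eqref{eqn_ric}. For $x\in M$ and $U,U'\in\ngo$ put $h_x(U,U')=\la U,U'\ra_x$, so that
\begin{equation}\label{eqn_equiv}
h_{qx}=h_x(\Ad(q)^{-1}\cdot,\Ad(q)^{-1}\cdot),\qquad q\in\Q.
\end{equation}
For an ideal $\ig\subset\ngo$ let $u_\ig=\frac12\log\det(h|_\ig)$, computed in a fixed basis of $\ig$.

Let $x$ be a point where $h_x$ is definite, and let $\hca_x$ be the normal space of $\N\cdot x$. For $Y\in\hca_x$ define $L_Y\in\End(\ngo)$ by $h(L_YU,U')=\la\nabla_YU,U'\ra$. Since $\la[U,U'],Y\ra=0$, it is $h$-symmetric, and so $L_Y=\frac12h^{-1}\partial_Yh$. Throughout, $(Y_k)$ denotes an orthonormal basis of $\hca_x$.

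If $X,X'$ are Killing fields and $X\phi$ is constant, then
\begin{equation}\label{eqn_hess}
\la\nabla_{\nabla\phi}X,X'\ra=-\la\nabla_{X'}X,\nabla\phi\ra=\nabla^2\phi(X,X').
\end{equation}
Thus, for $\N$-invariant $\phi$, the endomorphism $L_{\nabla\phi}$ is the block of $\nabla^2\phi$ tangent to the orbit. If $p$ is the $h$-orthogonal projection onto $\ig$, then $\la\nabla u_\ig,\nabla\phi\ra=\tr(pL_{\nabla\phi})$. Hence $u_\ig$ is tame.

\begin{lemma}\label{lem_laplace}
At points where $h$ is definite,
\[
\Delta u_\ig=\dim\ig+\tr(p\Ric_h)+2\sum_k\|(\Id-p)L_{Y_k}p\|^2+\sum_{a,k,l}\la\nabla_{Y_k}U_a,Y_l\ra^2,
\]
where $(U_a)$ is an $h$-orthonormal basis of $\ig$. The same holds for any nilpotent Lie algebra of Killing fields in place of $\ngo$.
\end{lemma}

\begin{proof}
Extend $(U_a)$ to a basis of $\ngo$ which is orthonormal at the given point. The indices $a,a'$ run over the basis of $\ig$, and $b,d$ over that of $\ngo$. Since $\frac12\Delta|U|^2=|\nabla U|^2+|U|^2$ for Killing fields,
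\[
\Delta u_\ig=\dim\ig+\sum_a|\nabla U_a|^2-\tfrac12\sum_{a,a'}|\nabla h_{aa'}|^2.
\]
The normal-normal components of the $\nabla U_a$ give the last term of the statement. The mixed components give $2\sum\|L_{Y_k}p\|^2$, and the normal derivatives of $h$ give $-2\sum\|pL_{Y_k}p\|^2$. By the Koszul formula, the remaining terms are
\[
\tfrac14\sum_{a,b,d}(c_{bd}^a-c_{ab}^d+c_{ad}^b)^2-\tfrac12\sum_{a,a',d}(c_{da}^{a'}+c_{da'}^a)^2 .
\]
When the squares are expanded, the cross terms add up to traces of maps $(\ad U)^2$ on $\ngo$ or on $\ig$, and these vanish. As $\ig$ is an ideal, what is left is $\frac14\sum(c_{bd}^a)^2+\frac12\sum(c_{ab}^d)^2-\sum(c_{ab}^d)^2$. By \eqref{eqn_ric} this is $\tr(p\Ric_h)$.
\end{proof}

The next lemma is a version of Bochner's theorem; compare \cite{Rong}.

\begin{lemma}\label{lem_free}
The group $\N$ is simply connected and acts freely. No non-zero vector of $\ngo$ is fixed by $\Ad(\Q)$.
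\end{lemma}

\begin{proof}
The group $\N$ has a unique maximal compact subgroup, which is a torus. It is normal in $\Q$, and $\Ad(\Q)$ preserves its integer lattice. Let $\ig$ be its Lie algebra, or else the line spanned by a fixed vector, and suppose that $\ig\ne0$. In both cases $y=\det(h|_\ig)$ is invariant. It does not vanish identically, because an effective torus action has free orbits. On $\{y>0\}$ the function $\log y$ is tame by \eqref{eqn_hess}, and Lemma \ref{lem_laplace}, applied to the abelian algebra $\ig$, gives $\Delta\log y>0$. This contradicts Corollary \ref{cor_max}. In particular $\N$ has no non-trivial compact subgroup, which implies the first claim.
\end{proof}

So $h$ is definite everywhere. With the notation of Proposition \ref{prop_weights} put
\[
u=u_\ngo,\qquad v=\sum_jc_j\,u_{\ngo_j},\qquad E_x=E_{h_x}.
\]
We also view $E$ as an invariant symmetric tensor on $M$ which vanishes on $\hca$. By \eqref{eqn_delta}, \eqref{eqn_equiv} and Proposition \ref{prop_weights} (iii), the tame functions $u-f$ and $v-f$ are invariant.

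\begin{proposition}\label{prop_hessian}
We have $\nabla^2f=E$. Moreover, $E$ is a derivation at every point, each $L_Y$ commutes with each $p_j$, and $\hca$ is integrable with totally geodesic leaves.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_laplace}, $\Delta v=\kappa+\Psi$, where $\Psi$ is the sum of $\tr(\Ric_hE)$ and of the squares in that lemma for the ideals $\ngo_j$, weighted by $c_j$. By Proposition \ref{prop_weights} (ii), each of these summands is non-negative. Put $e=\int|\nabla f|^2dm=\int\Delta f\,dm$. Lemma \ref{lem_tame} for $v-f$, together with \eqref{eqn_hess}, gives
\[
e=\kappa+\int\Psi\,dm,\qquad\int\la\nabla^2f,E\ra\,dm=\int\la\nabla v,\nabla f\ra\,dm=e.
\]
Using Lemma \ref{lem_bochner} and $|E|^2=\kappa$ we obtain
\[
\int|\nabla^2f-E|^2dm=e-2e+\kappa=-\int\Psi\,dm.
\]
Hence $\nabla^2f=E$ and $\Psi=0$. The vanishing of the summands of $\Psi$ gives the other claims. For the last one, notice that $\ngo_1=\ngo$, so that $\la\nabla_YY',U\ra=-\la\nabla_YU,Y'\ra=0$ for all $U\in\ngo$ and all sections $Y,Y'$ of $\hca$.
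\end{proof}

Thus $\hca$ is a flat connection on the principal bundle $M\to\N\backslash M$, whose base is complete and simply connected. Fix a leaf $P$. Then $(n,x)\mapsto n\cdot x$ is an isometry
\[
(\N\times P,\ h_x+g_P)\longrightarrow(M,g),
\]
where $h_x$ is regarded as a left-invariant metric on $\N$. We consider $L=\frac12h^{-1}dh$ as a one-form on $P$ with values in the fixed vector space $\End(\ngo)$, and put
\[
\divg L=\sum_k(\nabla_{Y_k}L)_{Y_k},\qquad T(Y,Y')=\tr(L_YL_{Y'}).
\]
Functions on $P$ are identified with $\N$-invariant functions on $M$, and on these we have $\Delta=\Delta_P+\la\nabla u,\nabla\,\cdot\,\ra$. For any metric of the form $h_x+g_P$, the submersion formulas \cite[9.36]{Bes} read
\begin{equation}\label{eqn_oneill}
\Ric^M|_\ngo=\Ric_h-\divg L-L_{\nabla u},\qquad\ric^M|_{TP}=\ric_P-\nabla_P^2u-T,
\end{equation}
and the mixed term $\ric^M(Y,U)$ at $x$ depends only on $h_x$, $L_Y$ and $U$.

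We need two rules for differentiation. If $A$ is an $\End(\ngo)$-valued function on $P$ and $A^*$ is its $h$-adjoint, then
\begin{equation}\label{eqn_adjoint}
\partial_Y(A^*)=(\partial_YA)^*+2[A^*,L_Y].
\end{equation}
If $\tau$ is a fixed tensor on $\ngo$, or a finite list of such tensors, then $y=\|\tau\|_h^2$ satisfies
\begin{equation}\label{eqn_convex}
\partial_Yy=2\la L_Y\cdot\tau,\tau\ra,\qquad\Delta_Py=2\la(\divg L)\cdot\tau,\tau\ra+4\sum_k\|L_{Y_k}\cdot\tau\|^2.
\end{equation}
This expresses the convexity of the Kempf--Ness function. For $\tau\neq0$ the first formula shows that $\log y$ is tame, and that
\begin{equation}\label{eqn_logconvex}
|\nabla y|^2\leq4y\sum_k\|L_{Y_k}\cdot\tau\|^2 .
\end{equation}

\begin{proposition}\label{prop_HE}
Along $P$, the endomorphism $E$ is constant and each $L_Y$ is a derivation. The function $u-f$ is constant, $\nabla u$ is parallel on $P$, and
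\[
\Ric_h=E-\Id,\qquad L_{\nabla u}=E,\qquad\divg L=0,\qquad\ric_P=-g_P+T.
\]
In particular, $\Delta_f=\Delta_P$ on $\N$-invariant functions.
\end{proposition}

\begin{proof}
By \eqref{eqn_adjoint} and Proposition \ref{prop_hessian}, $\partial_Yp_j$ is $h$-symmetric. It maps $\ngo$ into $\ngo_j$ and vanishes on $\ngo_j$, so it is zero. Hence $E$ is constant.

Consider the invariant function $s=-\tr\Ric_h=\frac14\|\mu\|_h^2$ and the number $\sigma=\|E-\Id\|^2=\dim\ngo-\kappa$. By Lemma \ref{lem_laplace} and Proposition \ref{prop_hessian},
\[
\Delta(u-f)=\sigma-s,
\]
so $\int s\,dm=\sigma$ by Lemma \ref{lem_tame}. The Einstein condition and \eqref{eqn_oneill} give $\divg L+L_{\nabla u}=\Ric_h+\Id$. By \eqref{eqn_mm} and \eqref{eqn_convex},
\begin{equation}\label{eqn_s}
\Delta s=2\big(\|\Ric_h\|^2-s\big)+\sum_k\|L_{Y_k}\cdot\mu\|^2.
\end{equation}
We claim that $s=\sigma$. If $\ngo$ is abelian, both are zero. Otherwise both are positive, and $s=\tr\big(\Ric_h(E-\Id)\big)\leq\sqrt\sigma\,\|\Ric_h\|$. Together with \eqref{eqn_logconvex} and \eqref{eqn_s} this gives $\Delta\log s\geq2(s/\sigma-1)$. By Corollary \ref{cor_max}, $s\leq\sigma$ or $s$ is constant. As $\int s\,dm=\sigma$, the claim follows.

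Now $\|\Ric_h\|^2-s=\|\Ric_h+\Id-E\|^2$, so \eqref{eqn_s} yields $\Ric_h=E-\Id$ and $L_Y\cdot\mu=0$. Furthermore $u-f$ is harmonic, hence constant by Corollary \ref{cor_max} applied to $e^{u-f}$. Thus $\nabla^2u=E$. This gives $L_{\nabla u}=E$ and, since $P$ is totally geodesic, $\nabla^2_Pu=0$. The remaining equations follow from \eqref{eqn_oneill}.
\end{proof}

\section{The general case}\label{sec_general}

We now take for $\Q$ the subgroup given by Lemma \ref{lem_parabolic}. It permutes the leaves of $\hca$, and $\N$ does so simply transitively. Hence $\Q=\Lambda\ltimes\N$, where $\Lambda$ is the stabilizer of $P$. The $\Lambda$-invariant functions on $P$ correspond to the invariant functions on $M$. By Lemma \ref{lem_reductive}, the Lie algebra $\lgo\simeq\qg/\ngo$ of $\Lambda$ has an $\Ad(\Lambda)$-invariant scalar product. Fix an orthonormal basis $(X_i)$ of it. The elements of $\lgo$ restrict to Killing fields of $P$.

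\begin{lemma}\label{lem_constant}
For $X\in\lgo$, the endomorphism $L_X$ is constant along $P$ and commutes with $L_Y$ for all $Y\in TP$.
\end{lemma}

\begin{proof}
Put $D_X=\ad X|_\ngo$. By \eqref{eqn_equiv}, $L_X=-\frac12(D_X+D_X^*)$, and $y=\sum_i\|D_{X_i}\|_h^2$ is $\Lambda$-invariant. We may assume that $y>0$. Since $\divg L=0$, formulas \eqref{eqn_convex} and \eqref{eqn_logconvex} give $\Delta_P\log y\geq0$. So $y$ is constant by Corollary \ref{cor_max}, and \eqref{eqn_convex} yields $[L_Y,D_X]=0$. Taking adjoints we get $[L_Y,D_X^*]=0$, and then $D_X^*$ is constant by \eqref{eqn_adjoint}.
\end{proof}

We will use the following consequence of the Omori--Yau principle \cite{CY}. On a complete manifold with Ricci curvature bounded below, a smooth function $y\geq0$ with $\Delta y\geq ay^2-by$, for constants $a,b>0$, satisfies $y\leq b/a$.

\begin{proposition}\label{prop_parallel}
Every $X\in\lgo$ is parallel on $P$, and $T(X,\cdot)=g_P(X,\cdot)$.
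\end{proposition}

\begin{proof}
Put $\theta_i=T(X_i,\cdot)$ and $a_i=\theta_i(X_i)=\tr L_{X_i}^2$. By Lemma \ref{lem_constant} the $a_i$ are constants. We bound $|\theta_i|$ and $|X_i|$ from above in terms of them.

Since $L=\frac12h^{-1}dh$, we have $dL(Y,Y')=-2[L_Y,L_{Y'}]$. Lemma \ref{lem_constant} therefore gives
\[
d\theta_i(Y,Y')=-2\tr\big(L_{X_i}[L_Y,L_{Y'}]\big)=0,\qquad\divg\theta_i=\tr(L_{X_i}\divg L)=0.
\]
Let $W_i$ be the vector field dual to $\theta_i$. By the Cauchy--Schwarz inequality for $T$,
\[
|W_i|^4=T(X_i,W_i)^2\leq a_i\,T(W_i,W_i).
\]
So $W_i=0$ if $a_i=0$. Otherwise, Bochner's formula for the harmonic form $\theta_i$ gives
\[
\tfrac12\Delta_P|W_i|^2\geq\ric_P(W_i,W_i)\geq a_i^{-1}|W_i|^4-|W_i|^2 .
\]
As $P$ is complete and $\ric_P\geq-g_P$, we conclude in both cases that $|W_i|^2\leq a_i$.

Next, let $a=\sum a_i$. The function $y=\sum|X_i|^2$ on $P$ is $\Lambda$-invariant. Its logarithm is tame by \eqref{eqn_hess}, since $X_if$ is constant and $X_i\eta_k=0$. Bochner's formula for Killing fields gives
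\[
\tfrac12\Delta_Py=\sum_i|\nabla X_i|^2+y-a,
\]
with derivatives taken in $P$. Since $\nabla X_i$ is skew-symmetric, $|\nabla_{X_i}X_i|^2\leq\frac12|X_i|^2|\nabla X_i|^2$. As $\nabla y=-2\sum\nabla_{X_i}X_i$, this implies $|\nabla y|^2\leq2y\sum|\nabla X_i|^2$. Hence $\Delta_P\log y\geq2(1-a/y)$ on $\{y>0\}$. This inequality excludes constants larger than $a$, so $y\leq a$ by Corollary \ref{cor_max}.

Combining the two bounds we obtain
\[
\sum_i|X_i-W_i|^2=y-2a+\sum_i|W_i|^2\leq0.
\]
Thus $X_i=W_i$. A Killing field dual to a closed form is parallel.
\end{proof}

Let $\ag$ be the Euclidean space of the parallel fields $X|_P$, $X\in\lgo$. By the de Rham theorem $P=\ag\times B$ isometrically, and $\Lambda_0$ acts by the translations of $\ag$. For $t\in\ag$, the derivation $L_t$ is constant and commutes with all $L_Y$. Therefore
\begin{equation}\label{eqn_ht}
h_{(t,b)}=h_{(0,b)}(e^{L_t}\cdot,e^{L_t}\cdot),\qquad\tr(L_tL_Y)=\la t,Y\ra\quad(Y\in TP).
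\end{equation}
For $Y\in TB$ the endomorphism $L_Y$ does not depend on $t$, and Proposition \ref{prop_HE} gives
\begin{equation}\label{eqn_base}
\divg_BL=0,\qquad\ric_B=-g_B+T|_{TB}.
\end{equation}
Let $\So=\ag\ltimes\N$ be the simply connected solvable group in which $t$ acts on $\N$ by the automorphism $e^{-L_t}$. By \eqref{eqn_ht},
\[
(M,g)=(\So\times B,\ g_b+g_B),
\]
where each $g_b=h_{(t,b)}+|dt|^2$ is a left-invariant metric on $\So$. The slices $\So\times\{b\}$ are the $\Q_0$-orbits.

\begin{lemma}\label{lem_orbits}
The slices $\So\times\{b\}$ are also the $\G_0$-orbits.
\end{lemma}

\begin{proof}
Fix $x=(t,b)\in P$. For $X\in\ggo$ let $\pi(X)\in T_bB$ be the $B$-component of $X(x)$. The linear map $\pi$ vanishes on $\qg$. By Lemma \ref{lem_parabolic} there is $A\in\lgo$ such that $\ad A$ is invertible on $\ggo/\qg$. Since $\exp(\tau A)$ acts on $P$ by a translation, the $B$-component of $X$ at $\exp(\tau A)\cdot x$ is $\pi(e^{-\tau\ad A}X)$.

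On the other hand, $P$ is totally geodesic, so the part of $X$ tangent to $P$ is a Killing field of $\ag\times B$. Along a line in $\ag\times\{b\}$ it is a Jacobi field with vanishing curvature term, hence an affine function of $\tau$. It follows that $\pi\circ(\ad A)^2=0$, and so $\pi=0$. Every $\Q_0$-orbit meets $P$, and is thus open in the $\G_0$-orbit containing it. The latter is connected, which proves the lemma.
\end{proof}

\section{Splitting}\label{sec_splitting}

\begin{proof}[Proof of Theorem \ref{thm_structure}]
Apply Section \ref{sec_general} to $\G=\Iso(M,g)$. Part (ii) is \eqref{eqn_base}, and the first claim in (i) is Lemma \ref{lem_orbits}.

Let $\Phi_\tau$ be the flow of the parallel field $\nabla u$ on $P$. Since $L_{\nabla u}=E$ is a constant derivation, the maps $(n,x)\mapsto(e^{-\tau E}(n),\Phi_\tau(x))$ are isometries of $M$. They lie in $\G_0$, so $\nabla u\in\ag$ by Lemma \ref{lem_orbits}. Hence $\tr L_Y=\partial_Yu=0$ for $Y\in TB$, which means that the slices are minimal.

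Now apply \eqref{eqn_oneill} to a slice $\N\times\ag\times\{b\}$. Its Ricci curvature is $\Ric_h-E=-\Id$ on $\ngo$, and $-T=-g_P$ on $\ag$. Its mixed terms agree with those of $M$, so they vanish. Thus $\ric(g_b)=-g_b$.

Finally, along a curve $b(\tau)$ in $B$ solve $\varphi'=\varphi L_{b'}$ with $\varphi(0)=\Id$. Each $\varphi(\tau)$ is an automorphism of $\ngo$ commuting with all $L_t$, $t\in\ag$. Moreover $h_{(0,b(\tau))}=h_{(0,b(0))}(\varphi\cdot,\varphi\cdot)$, since both sides solve the same linear differential equation. Extended by the identity of $\ag$, the map $\varphi(\tau)$ defines an automorphism of $\So$ which is an isometry from $g_{b(\tau)}$ to $g_{b(0)}$.
\end{proof}

The other two theorems follow from the next result, in which $\G$ is again any closed subgroup satisfying (C) or (F).

\begin{proposition}\label{prop_product}
Suppose that $\G=\G_0\Z$, where $\Z$ is the centralizer of $\G_0$ in $\G$. Then $M=\So\times B$ is a Riemannian product, $\G_0$ acts only on the first factor, and $\Z$ acts only on the second.
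\end{proposition}

\begin{proof}
The group $\G$ preserves the foliation by $\G_0$-orbits and the orthogonal foliation. So it acts on $\So\times B$ by products of diffeomorphisms, and $\G_0$ acts trivially on $B$ and effectively on $\So$.

Let $z\in\Z$. By Lemma \ref{lem_parabolic}, $z\in\Q$, say $z=n\lambda$ with $n\in\N$ and $\lambda\in\Lambda$. On $\ngo$ we have $\Ad(\lambda)=\Ad(n)^{-1}$. This map commutes with $E$, because $E$ is invariant and constant along $P$. But $E$ is a positive derivation, so $\Ad(n)^{-1}-\Id$ maps each eigenspace of $E$ into the sum of those with larger eigenvalues. Hence $\Ad(\lambda)|_\ngo=\Id$. Thus $\lambda$ commutes with $\N$, and $h_{\lambda x}=h_x$ for $x\in P$.

The $\ag$-coordinate of $x\in P$ is determined by $h_x$. Indeed, for $t\in\ag$ consider the function
\[
x\mapsto\tfrac12\sum_\alpha\alpha\log\det\big(h_x|_{\ker(L_t-\alpha)}\big),
\]
where $\alpha$ runs over the eigenvalues of $L_t$. By \eqref{eqn_ht} its derivative in a direction $Y$ is $\tr(L_tL_Y)=\la t,Y\ra$. Consequently $\lambda$ preserves the $\ag$-coordinate, and acts trivially on $\So=\N\times\ag$.

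It follows that $z$ and $n$ induce the same map of $\So$. Hence $n$ is central in $\G_0$, and then in $\G=\G_0\Z$. Its logarithm in $\ngo$ is fixed by $\Ad(\Q)$, so $n=e$ by Lemma \ref{lem_free}. We have shown that $\Z$ acts trivially on $\So$ and that $h_{(0,zb)}=h_{(0,b)}$.

If $\ngo=0$, then $\ag=0$ by \eqref{eqn_ht} and we are done. Otherwise fix a basis $(U_a)$ of $\ngo$, and consider
\[
y(b)=\sum_ah_{(0,b)}(U_a,U_a)
\]
as a function on $M$. It is $\G$-invariant. By \eqref{eqn_convex}, \eqref{eqn_logconvex} and \eqref{eqn_base} we have $\Delta_P\log y\geq0$. The function $\log y$ is tame, because $\|L_Y\|\leq\|L_{t+Y}\|$ for $t\in\ag$ and $Y\in TB$ by \eqref{eqn_ht}. So $y$ is constant by Corollary \ref{cor_max}, and \eqref{eqn_convex} gives $L_Y=0$ for all $Y\in TB$. That is, $g_b$ does not depend on $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_split}]
Replace the given group by the closure of its image in $\Iso(M,g)$. This does not change the orbits if the action is proper. Let $\G$ be the group of all lifts of its elements to the universal cover $\tilde M$. It is closed and satisfies (C). The deck group $\Gamma$ is discrete and normal in $\G$, so it centralizes $\G_0$, and $\G=\G_0\Gamma$ by connectedness. By Proposition \ref{prop_product}, $M=\So\times(\Gamma\backslash B)$ isometrically. Both factors are Einstein, and the second is the compact orbit space $\G\backslash\tilde M$.
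\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_finite}]
Let $M$ be the universal cover. The group $\G=\Iso(M,g)$ satisfies (F), so it is unimodular by Lemma \ref{lem_lattice}. Apply Section \ref{sec_nil} with $\Q=\G$. As $\delta=1$, the tame function $v$ is invariant, and $\Delta v\geq\kappa$. Lemma \ref{lem_tame} forces $\kappa=0$. So the nilradical of $\ggo$ is trivial, and $\ggo$ is semisimple.

The inner automorphisms have finite index in $\Aut(\ggo)$. Hence the open subgroup $\G_0\Z$ has finite index in $\G$, and it also satisfies (F). Proposition \ref{prop_product} gives a Riemannian product $M=\So\times B$. Since $\G_0$ acts trivially on $B$, the group $\Iso(B)$ is discrete. The center of $\G_0$ lies in $\Z$, so it acts trivially on both factors and is trivial. The semisimple group $\G_0$ acts effectively and transitively on the contractible manifold $\So$, with compact isotropy. The isotropy is therefore maximal compact, and $\So$ is a symmetric space of non-compact type.
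\end{proof}

\section{Applications}\label{sec_applications}

For transitive actions, Theorem \ref{thm_split} recovers the solution of the Alekseevskii conjecture given in \cite{BL23}, which was not used above. We record two consequences of Theorem \ref{thm_finite}. The first says that a single local symmetry characterizes locally symmetric spaces.

\begin{corollary}
Let $X$ be a negative Einstein manifold of finite volume whose universal cover $\tilde X$ is de Rham irreducible. If $X$ is not locally symmetric, then no open subset of $X$ carries a non-zero Killing field, and $\pi_1(X)$ has finite index in $\Iso(\tilde X)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm_finite} the group $\Iso(\tilde X)$ is discrete, and by Lemma \ref{lem_lattice} the index is finite. Einstein metrics are real analytic \cite[5.26]{Bes}, so every germ of a Killing field extends to $\tilde X$ by \cite{Nom}.
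\end{proof}

The second extends the splitting of Nadel and Frankel to quotients of finite volume. It applies to universal covers of bounded pseudoconvex domains, which carry complete K\"ahler--Einstein metrics \cite{MY}.

\begin{corollary}\label{cor_kahler}
Let $X$ be a complete K\"ahler--Einstein manifold of negative scalar curvature and finite volume. Then its universal cover is biholomorphic to the product of a bounded symmetric domain, possibly a point, and a complex manifold with discrete automorphism group.
\end{corollary}

\begin{proof}
There is no flat de Rham factor, so both factors in Theorem \ref{thm_finite} are K\"ahler, and the first is Hermitian symmetric. A complete K\"ahler metric with $\ric=-g$ is unique \cite{MY}. Hence the automorphisms of the second factor are isometries.
\end{proof}

\begin{appendix}

\section{Harmonic densities}\label{app_harmonic}

Here we prove Proposition \ref{prop_measure}. We use three facts about complete manifolds with Ricci curvature bounded below.
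\begin{itemize}
\item A positive harmonic function $w$ has $|\nabla\log w|$ bounded \cite{CY}.
\item If the volume is finite, then positive harmonic functions and bounded subharmonic functions are constant \cite{CY}.
\item There is a smooth proper function $\rho\geq0$ with $|\nabla\rho|$ and $|\Delta\rho|$ bounded \cite[Ch.~I, \S4]{SY}.
\end{itemize}

Let $dq$ be a right Haar measure on $\Q$, so that $\int F(q^{-1})\,dq=\int F(q)\delta(q)^{-1}dq$. For a function $\phi$ on $M$ put $\bar\phi(x)=\int\phi(qx)\,dq$. Since the action is proper, it has a \emph{cut-off function}: a smooth $\chi\geq0$ with $\bar\chi=1$, whose support meets $\Q\cdot K$ in a compact set for every compact $K$.

Call a function $w$ a \emph{density} if $w(qx)=\delta(q)w(x)$. For example, $w_0(x)=\int\chi(qx)\delta(q)^{-1}dq$ is a smooth positive density. Inserting $\bar\chi=1$ and substituting $q^{-1}x$ for $x$, we get
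\begin{equation}\label{eqn_unfold}
\int_M\phi\,w=\int_M\chi\,\bar\phi\,w
\end{equation}
for every density $w$. This is valid if $\phi,w\geq0$, or if both are continuous and $\phi$ has compact support. In particular, $I(w):=\int_M\chi w$ does not depend on $\chi$ when $w\geq0$.

\begin{lemma}\label{lem_lattice}
In case (F), $\G$ is unimodular, $\Gamma$ is a lattice in $\G$, and a cut-off function $\chi_\G$ for $\G$ is integrable.
\end{lemma}

\begin{proof}
Give $\G$ the left Haar measure obtained from the right one by inversion. Integrating $(\gamma,x)\mapsto\chi_\G(\gamma^{-1}x)$ over $\Gamma\backslash(\G\times M)$ in the two possible orders gives
\[
\vol(\Gamma\backslash\G)\int_M\chi_\G=\vol(\Gamma\backslash M)<\infty .
\]
Right translations rescale the finite measure on $\Gamma\backslash\G$ by the modular function, which must therefore be trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_measure}]
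In case (C) put $\eta_k=1$. In case (F) take $\rho$ as above on $\Gamma\backslash M$, and a smooth non-increasing function $\zeta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\eta_k(x)$ be the average of $\zeta(\rho(\gamma x)/k)$ over $\gamma\in\Gamma\backslash\G$. These functions are smooth and $\G$-invariant, and they increase to $1$. Their supports are compact modulo $\G$, hence modulo $\Q$, and they satisfy (ii).

Fix a non-zero $\eta=\eta_k$. Let $\gca$ be the minimal Green operator of $-\Delta+\eta$. Its kernel is positive, symmetric and $\G$-invariant, and $\gca\eta\leq1$ because $1$ is a supersolution. The bounded $\G$-invariant function $y=1-\gca\eta\geq0$ satisfies $\Delta y=\eta y$. In both cases it is constant, and hence zero. Thus $\gca\eta=1$.

For a density $w\geq0$ put $Rw=\gca(\eta w)$, again a density. Apply \eqref{eqn_unfold} to $\phi=\gca(\chi\eta)$, for which $\bar\phi=\gca\eta=1$. This gives
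\begin{equation}\label{eqn_mass}
I(\eta\,Rw)=\int_M\gca(\chi\eta)\,\eta w=I(\eta w).
\end{equation}
So $Rw_0$ is finite somewhere. By Harnack's inequality it is finite and smooth everywhere.

Consider the Banach space of continuous densities on the support of $\eta$, with the norm $\sup|w|/w_0$. We have $|Rw|\leq\|w\|Rw_0$ on $M$. Since the support of $\eta$ is compact modulo $\Q$, interior elliptic estimates show that $R$ is a compact operator on this space. It maps non-zero, non-negative elements to strictly positive ones. By the Krein--Rutman theorem it has a positive eigenvector $w$, and by \eqref{eqn_mass} the eigenvalue is $1$. Extend $w$ to $M$ as $Rw$. Then $(-\Delta+\eta)w=\eta w$, so $w$ is a positive harmonic density, and $f=-\log w$ satisfies (i).

We claim that $I(w)<\infty$. This is clear in case (C). In case (F), let $\xi$ be a cut-off function for the left action of $\Q$ on $\G$; it has compact support. The function $\phi(x)=\int_\G\xi(\gamma)\chi_\G(\gamma^{-1}x)\,d\gamma$ satisfies $\bar\phi=1$. By \eqref{eqn_unfold},
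\[
I(w)=\int_M\chi_\G\,\tilde w,\qquad\text{where}\quad\tilde w(x)=\int_\G\xi(\gamma)\,w(\gamma x)\,d\gamma.
\]
Formula \eqref{eqn_unfold} holds equally for the action of $\Q$ on $\G$, so $\tilde w$ does not depend on $\xi$. Replacing $\xi$ by its right translates shows that $\tilde w$ is $\G$-invariant. It is therefore a positive harmonic function on $\Gamma\backslash M$, hence constant. The claim now follows from Lemma \ref{lem_lattice}.

Normalize $w$ by $I(w)=1$ and put $dm=\chi w\,d\!\vol$. Then (iii) holds because $\chi$ is positive somewhere on each orbit. If $W$ is as in (iv), then $W\chi$ has compact support and $\overline{W\chi}=W\bar\chi=0$. By \eqref{eqn_unfold},
\[
\int(\divg W-\la\nabla f,W\ra)\,dm=\int_M\chi\divg(wW)=-\int_M(W\chi)\,w=0.\qedhere
\]
\end{proof}

\section{The subgroup $\Q$}\label{app_parabolic}

The structure theory used below can be found in \cite{Kna}.

\begin{lemma}\label{lem_reductive}
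Let $\qg$ be a real Lie algebra with nilradical $\ngo$. Every automorphism of $\qg$ acts on $\qg/\ngo$ with determinant $\pm1$. If $\qg/\rad\qg$ is compact, then $\Aut(\qg)$ preserves a scalar product on $\qg/\ngo$.
\end{lemma}

\begin{proof}
Since $[\qg,\rad\qg]\subset\ngo$, the algebra $\qg/\ngo$ is the direct sum of a semisimple ideal and its center $\rad\qg/\ngo$. Automorphisms preserve both summands, and they preserve the Killing form of the first, which is definite in the compact case. They also permute the finitely many complex weights $\alpha$ of the adjoint representation of $\rad\qg$, whose common kernel is $\ngo$. So they preserve the positive definite form $\sum|\alpha|^2$ on the second summand.
\end{proof}

\begin{lemma}\label{lem_parabolic}
There is a closed subgroup $\Q\subset\G$, containing the centralizer of $\G_0$, such that $\Q\backslash\G$ and $\qg/\rad\qg$ are compact. Moreover, there is $A\in\qg$ such that $\ad(A+U)$ is invertible on $\ggo/\qg$ for all $U$ in the nilradical of $\qg$.
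\end{lemma}

\begin{proof}
Let $\rg=\rad\ggo$, and let $\pg_0=\mg_0\oplus\ag_0\oplus\ngo_0$ be a minimal parabolic subalgebra of $\ggo/\rg$. Let $\qg$ be its preimage in $\ggo$, and let $\Q$ be the normalizer of $\qg$ in $\G$. This group is closed and contains the centralizer of $\G_0$. Its Lie algebra is $\qg$, because $\pg_0$ is its own normalizer.

The minimal parabolic subalgebras of $\ggo/\rg$ form a single compact orbit of the inner automorphism group. This set is preserved by $\G$, so it is homeomorphic to $\G/\Q$. The algebra $\qg/\rad\qg\simeq[\mg_0,\mg_0]$ is compact.

Let $A$ be a lift of a regular element of $\ag_0$. Its eigenvalues on $\ggo/\qg$ are the values of the negative restricted roots, so they are non-zero. The nilradical of $\qg$ maps into the nilradical $\ngo_0$ of $\pg_0$, which raises restricted weights. Adding one of its elements to $A$ therefore does not change these eigenvalues.
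\end{proof}

\end{appendix}

\end{document}
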